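\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inte}{\operatorname{int}}

\title{Deformations and finiteness of taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed atoroidal $3$-manifold admits only finitely many cooriented taut foliations up to isotopy and deformation through taut foliations of class $C^0$. This is the analogue for foliations of the finiteness theorem of Colin, Giroux and Honda for tight contact structures. The main step is to show that the space of taut foliations on such a manifold is locally path connected, even near foliations with compact leaves or other transverse invariant measures.
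\end{abstract}
\maketitle

\section{Introduction}

Since the work of Eliashberg and Thurston \cite{ET}, taut foliations and tight contact structures have been studied side by side. On the contact side the coarse classification is known: by Colin, Giroux and Honda \cite{CGH}, a closed atoroidal $3$-manifold has finitely many tight contact structures up to isotopy. The same statement is false for foliations, as one can blow up a leaf and insert holonomy. For contact structures, however, isotopy is the same as deformation. The appropriate question is therefore whether taut foliations fall into finitely many \emph{deformation} classes.

Finiteness has been known for coarser relations. Kronheimer and Mrowka \cite{KM} showed that taut foliations occupy finitely many homotopy classes of plane fields, and Gabai \cite{Gab} refined this to finiteness up to coarse isotopy, which compares the positions of the tangent planes. If Reeb components are allowed along the way, then the homotopy class is the only deformation invariant of a smooth taut foliation, by Eynard-Bontemps \cite{Eyn}. This is no longer so for deformations through taut foliations, as Vogel \cite{Vog} and Bowden \cite{Bow} showed using contact approximations. Bowden's methods separate only finitely many classes modulo diffeomorphism on a given manifold, and he points out the difficulty of finding infinitely many. Contact topology has not provided an upper bound either. Massoni \cite{Mas} constructs foliations from pairs of contact structures, but the contact approximations of a foliation are not known to determine its deformation class. Our main result settles the question for atoroidal manifolds in the $C^0$ category.

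\begin{thmx}\label{A}
A closed, oriented, atoroidal $3$-manifold admits only finitely many cooriented taut foliations up to isotopy and deformation through taut $C^0$-foliations.
\end{thmx}

\noindent In particular this holds for every closed oriented hyperbolic $3$-manifold. The foliations along our deformations have smooth leaves, and both their plaques and their tangent planes vary continuously (cf.\ Section \ref{flat}). We make no claim about transversely smooth deformations. For the weak foliations of Anosov flows, finiteness follows from the recent finiteness theorems for such flows due to Bowden--Colin \cite{BC} and Gabai--Li \cite{GL}. We do not use these results.

Theorem \ref{A} is obtained by combining Gabai's work on Kneser normal form with the following local statement, which plays the role of Gray's Stability Theorem.

\begin{thmx}\label{B}
The space of cooriented taut $C^0$-foliations on a closed, oriented, atoroidal $3$-manifold is locally path connected. In particular, its path components are open and closed.
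\end{thmx}

The proof has two parts. Interpolating between two nearby foliations creates a small amount of curvature. If no minimal set has an invariant measure, this curvature can be pushed along the leaves into annuli with contracting holonomy, where it is absorbed. The idea of doing so goes back to \cite{ET} and to Li's laminar branched surfaces \cite{Li}. Our task is to do it in families.

Near a measured minimal set there are no such annuli, and nearby foliations can have intricate holonomy on arbitrarily small scales. Here we work with once-holed tori in the leaves. If the boundary holonomy of such a torus has a fixed point, then the holonomy inside it can be deformed so as to have bounded complexity. A counting argument, based on the polynomial growth of the leaves, shows that such a fixed point can always be created. This part is guided by Giroux's analysis of the twisting number \cite{Gir}, although it uses no contact topology. Treating a commutator equation as a conjugacy problem is classical \cite{EHN}, and was used for perturbations of surface group actions by Alonso, Brum and Rivas \cite{ABR}. The search for a simple curve with a fixed point in a once-holed torus also appears in the work of Mann and Wolff \cite{MW}.

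\subsection*{Outline of paper:} In Section \ref{flat} we encode foliations as flat connections, and in Section \ref{sinks} we treat foliations without measured minimal sets. Section \ref{comm} concerns commutators of homeomorphisms of the line. These results are applied near measured minimal sets in Section \ref{handles}, and the main theorems are proved in Section \ref{final}.

\subsection*{Conventions:} Throughout, $M$ is a closed, connected, oriented $3$-manifold which is \emph{atoroidal}, meaning irreducible and without embedded incompressible tori. Foliations are cooriented, isotopies are through homeomorphisms, and homeomorphisms of intervals are increasing. A \emph{clopen} set is one that is open and closed.

\section{Foliations and flat connections}\label{flat}

\subsection{The space of foliations:} By a foliation we mean one whose plaques are given in smooth local coordinates as graphs $z=f(x,y,t)$. Here $f(0,0,t)=t$, the function $f$ is strictly increasing in $t$, and $f$ and all its derivatives in $x,y$ are continuous. Foliations converge if these functions and derivatives converge locally uniformly. In particular, their tangent plane fields then converge uniformly. Every topological foliation is isotopic to one of this kind \cite{Cal1}.

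A foliation is \emph{taut} if every leaf meets a closed topological transversal. This is an open condition. We shall use the following standard facts.
\begin{itemize}
\item A foliation without torus leaves is taut, and the leaves of a taut foliation are $\pi_1$-injective \cite{Cal2}, \cite{Sol}. Thus compact leaves of taut foliations of $M$ have genus at least $2$.
\item A taut foliation of $M$ has a continuous leafwise hyperbolic metric \cite{Can}, \cite[Chapter 7]{Cal2}.
\item The union of the compact leaves is closed, and there are only finitely many other minimal sets \cite[Chapter V]{HH}.
\end{itemize}

\subsection{Frames:} A \emph{frame} consists of a smooth nonsingular vector field $V$ and a compact embedded surface $P$ transverse to $V$. We require that every half-orbit meets $\inte P$ and that $\partial P$ is in general position with respect to the flow. The components of $P$ are called \emph{plates}. A foliation is \emph{carried} by the frame if it is positively transverse to $V$ and each plate lies in a leaf.

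Every foliation $\F$ is carried by a frame whose plates are discs: choose a transverse $V$ and sufficiently many small disjoint discs in leaves. Note also that, given finitely many disjoint discs in leaves of $\F$, any nearby foliation can be made tangent to them by a small smooth isotopy along $V$ supported near the discs.

Cutting $M$ along $P$ gives a space $N$ fibered by compact orbit segments. The space of fibers is a branched surface $B$, which we triangulate so that the branch locus lies in the $1$-skeleton. Let $T$ be the disjoint union of the fibers over the vertices. Over each triangle lies a \emph{prism}. Over each edge lies a rectangle, which is cut in two by $\partial P$ if the edge is in the branch locus. The resulting rectangles are called \emph{walls}. Each wall lies in two prisms, and its two vertical sides are subintervals of $T$.

\begin{defn}
A \textbf{connection} assigns to each wall a homeomorphism between its vertical sides. Its \textbf{curvature} in a prism is the holonomy around the boundary of that prism. We write $X$ for the space of \textbf{flat} connections, whose curvatures are all trivial.
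\end{defn}

\noindent The space of connections is convex and, with the uniform topology, completely metrizable. The subspace $X$ is closed. A foliation carried by the frame determines a point of $X$, and we can reverse this as follows.

\begin{lem}\label{section}
The map from carried foliations to $X$ has a continuous section, which can be chosen to pass through any given carried foliation $\F$. Two carried foliations with the same connection are joined by linear interpolation of their plaques.
\end{lem}
\begin{proof}
For each vertex $v$ choose a foliation $\F_v$ of the part of $N$ over the open star of $v$, transverse to $V$ and tangent to the plates. If $\F$ is given, use its restriction. Choose a partition of unity $\{\rho_v\}$ subordinate to the open stars and smooth on each sheet of $B$. A flat connection matches the three vertical edges of each prism. For a matched triple $(t_0,t_1,t_2)$ take the plaques of the $\F_{v_i}$ through the $t_i$, and average them with weights $\rho_{v_i}$, using the flow time along the fibers. These averages fit together to give the required foliation. The last statement is clear.
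\end{proof}

\noindent From now on we speak of the leaves and the holonomy of a flat connection.

\subsection{Gauge transformations and blow-ups:} A \emph{collapse} is a continuous non-decreasing map $\pi\colon T\to T$ fixing the endpoints of the sides of all walls. An injective collapse is a \emph{gauge transformation}. We say that $\psi$ collapses to $\varphi$ if $\pi\psi=\varphi\pi$ on each wall. For flat connections, conjugating $\psi$ by $(1-s)\id+s\pi$ then gives a path in $X$ that tends to $\varphi$ as $s\to1$. Hence $\psi$ and $\varphi$ lie in the same path component.

If the plates are discs, we can \emph{blow up} a leaf $L$ of $\varphi$, inserting the foliated interval bundle given by any action of $\pi_1(L)$ on $[0,1]$. The result collapses to $\varphi$, and so can be taken arbitrarily close to $\varphi$. The same applies to countably many leaves at once.

Our source of compactness is an averaging trick of Deroin, Kleptsyn and Navas \cite{DKN}.

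\begin{lem}\label{compact}
Let $\varphi_n$ be connections. For each $n$ suppose we are also given at most $m$ homeomorphisms between compact subintervals of $T$, and a set $Q_n\subset T$ of at most $m$ points. After passing to a subsequence there are gauge transformations $k_n$ such that:
\begin{enumerate}
\item the wall maps and the additional maps, conjugated by $k_n$, converge to homeomorphisms;
\item the maps $k_n^{-1}$ converge to a collapse;
\item distinct points of $k_n(Q_n)$ stay a definite distance apart.
\end{enumerate}
The $k_n$ can be taken as close to the identity as we wish.
\end{lem}
\begin{proof}
Add to $Q_n$ the endpoints of the domains and ranges of all the maps. Let $\nu_n$ be the sum of Lebesgue measure and the normalised Lebesgue measures of the components of $T\setminus Q_n$. If $r$ is the number of maps and inverses, put
\[\mu_n=\sum_g(2r)^{-|g|}g_*\nu_n,\]
summing over all words $g$ in them, each on its natural domain. These measures are non-atomic, have bounded mass and dominate $\nu_n$. Each letter $g$ satisfies $g_*\mu_n\le2r\mu_n$. Let $k_n$ take $\mu_n$ to a multiple of Lebesgue measure between any two consecutive endpoints of sides of walls. The multiples are bounded above and below. Hence (3) holds, the $k_n^{-1}$ are uniformly Lipschitz, and the conjugated maps are uniformly bi-Lipschitz. These properties persist for $(1-\epsilon)\id+\epsilon k_n$, and we conclude by the Arzel\`a--Ascoli Theorem.
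\end{proof}

\section{Deformations in the absence of invariant measures}\label{sinks}

Until the proof of Theorem \ref{B} we fix a frame whose plates are discs and which carries only taut foliations. A \emph{plaque} will now be a piece of a leaf in a prism. Since plates are discs, leafwise paths can be pushed off them. They are then represented by chains of plaques that cross walls in their interiors.

\subsection{Sinks:} Call a minimal set \emph{measured} if it supports a transverse invariant measure. The following is a topological form of a theorem of Sacksteder \cite{Sac} (cf.\ \cite{DKN}).

\begin{lem}\label{sack}
A minimal set $\MM$ is measured if and only if the holonomy of every leafwise loop in $\MM$ fixes all nearby points of $\MM$.
\end{lem}
\begin{proof}
The condition is clearly necessary. For the converse we may assume that $\MM$ is not a compact leaf. Take a closed transversal through a point $y\in\MM$ and a small arc $U$ around $y$. By a translate of $U$ we mean an image of $\overline U$ in the transversal under holonomy.

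Suppose that there are arbitrarily short translates. By minimality some holonomy $g$ then maps $\overline U$ into so small a neighbourhood of $y$ that it moves another point $y'\in\MM\cap U$. The points $g^n(y')$ converge to a fixed point of $g$ in $\MM$, contradicting the assumption.

So there is a family of disjoint translates of maximal finite cardinality, and this cardinality tends to infinity as $U$ shrinks. The number of its members in any arc is within $2$ of the largest number of disjoint translates in that arc, which is a holonomy invariant. Thus the normalised counting measures on the corresponding images of $y$ accumulate on an invariant measure.
\end{proof}

\begin{defn}
A \textbf{sink} is a cyclic sequence of prisms joined by walls, together with a compact interval $I_0$ of plaques in the first prism. We require that its successive holonomy images $I_1,\dots,I_\ell$ cross the walls in their interiors, that $I_0,\dots,I_{\ell-1}$ are disjoint sets of plaques, and that $I_\ell\subset\inte I_0$. A \textbf{mouth} is an open interval whose closure lies in $\inte I_0\setminus I_\ell$.
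\end{defn}

\begin{lem}\label{sink}
If a minimal set $\MM$ is not measured, then every neighbourhood of $\MM$ contains a sink with a mouth that meets $\MM$.
\end{lem}
\begin{proof}
Decompose the loop given by Lemma \ref{sack} into simple cycles of plaques. One of these has holonomy $a$ that moves points of $\MM$ arbitrarily near its base point. After replacing the cycle by a parallel one, and reversing directions if necessary, we obtain a simple cycle $\gamma$ through $p\in\MM$ such that $a(y)<y$ on $(p,p+\epsilon]$ and $\MM$ accumulates on $p$ from above. For small $\epsilon$ the images of $(p,p+\epsilon)$ in the successive prisms of $\gamma$ are disjoint. Let $Y$ be their union. The leaf $L$ of $p$ meets $Y$, and we choose $\epsilon$ so that $p+\epsilon\notin L$.

Take a shortest chain of plaques in $L\setminus P$ from $\gamma$ to $Y$. Let $Z$ be a compact interval of plaques whose lowest member is the first plaque of this chain. If $Z$ is thin enough, its images along the chain are disjoint, and they avoid $Y$ until the last one, which lies in $Y$. Its further images along $\gamma$ are disjoint and converge to $\gamma$. Let $Z'$ be the first of them that lies in $\inte Z$. A slight enlargement $I_0$ of $Z'$ defines a sink. The image $I_\ell$ lies in $Z'$ and misses its lowest plaque, which belongs to $L$. A small interval around this plaque is the required mouth.
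\end{proof}

\subsection{Absorbing curvature:}

\begin{prop}\label{drain}
If $\varphi\in X$ has no measured minimal set, then it has a neighbourhood that is contained in every clopen subset of $X$ which meets it.
\end{prop}
\begin{proof}
There are finitely many minimal sets, so by Lemma \ref{sink} there are finitely many disjoint sinks, each with a mouth, such that every leaf meets a mouth. Thus the plaques of each prism are covered by finitely many relatively open intervals, each of whose closures is carried into a mouth by some chain. For an interval ending on a plate, the chain first runs along the plate and then leaves it.

Let $\psi$ be any connection near $\varphi$. Write each curvature as a product of homeomorphisms supported in these intervals. This can be done continuously in $\psi$, with trivial factors when the curvature is trivial. Changing one wall map affects only the two adjacent prisms. In this way we can remove a factor from one curvature, at the cost of inserting its transport in the other. We push all factors along their chains, one after another. This gives a connection near $\varphi$ whose curvature is supported in the mouths. It depends continuously on $\psi$, and equals $\psi$ if $\psi$ is flat.

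Apply this to the segment from $\varphi$ to a nearby $\varphi'\in X$, and call the resulting path $\psi_t$. The sinks are disjoint, so we can treat them simultaneously, and we describe only one. Let $a_t\colon I_0\to\inte I_0$ be its holonomy and $h_t$ the curvature in its mouth $U$. Given a homeomorphism $x$ supported in $I_0$, push $x$ once around the sink. We call this \emph{shearing} by $x$. The changes cancel in all the intermediate prisms, and the sheared connection is flat precisely when
\begin{equation}\label{shear}
x=h_t\cdot a_txa_t^{-1}.
\end{equation}
The intervals $a_t^j(U)$ are disjoint, so $x_t=\prod_{j\ge0}a_t^jh_ta_t^{-j}$ is a homeomorphism solving \eqref{shear}. Let $\varphi_t$ be the resulting flat connection. Then $\varphi_0=\varphi$ and $\varphi_1=\varphi'$.

The family $\varphi_t$ need not be continuous, because fixed points of $a_t$ may disappear. We claim nevertheless that $\{t\mid\varphi_t\in C\}$ is closed for every clopen $C\subset X$. Applied to $C$ and to its complement, this proves the proposition.

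Let $t_n\to t$ with $\varphi_{t_n}\in C$. Apply Lemma \ref{compact} to $\psi_{t_n}$ and $x_{t_n}$, and denote the limits by hats. Then $\hat\psi$ collapses to $\psi_t$ by some $\pi$, the map $\hat x$ solves \eqref{shear} for $\hat a$ and $\hat h$, and $\hat\psi$ sheared by $\hat x$ lies in $C$. On the interval $Z=\bigcap_j\hat a^j(\hat I_0)$ the map $\hat x$ commutes with $\hat a$. It fixes every fixed point of $\hat a$, since $x_{t_n}(y)$ lies between $a_{t_n}(y)$ and $a_{t_n}^{-1}(y)$ wherever both are defined.

On each component of $Z\setminus\mathrm{Fix}(\hat a)$ choose a coordinate in which $\hat a$ is a translation, and interpolate linearly from $\hat x$ to the identity. This is a path of solutions of \eqref{shear}, ending at $\prod_j\hat a^j\hat h\hat a^{-j}$. The map $\pi$ intertwines this product with $x_t$. So the corresponding connection, which lies in $C$, collapses to $\varphi_t$. Hence $\varphi_t\in C$.
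\end{proof}

\section{Deformations of commutators}\label{comm}

In this section $a,b$ are homeomorphisms of $\R$. We put
\[u=[a,b]=aba^{-1}b^{-1},\qquad c=bab^{-1}=u^{-1}a.\]
Given $u$ and $a$, finding $b$ amounts to conjugating $a$ to $u^{-1}a$. The \emph{sign function} of a homeomorphism $f$ is the sign of $f-\id$. Its \emph{sign intervals} are the components of $\R\setminus\mathrm{Fix}(f)$, and a \emph{step} of $f$ is a closed interval with ends $x$ and $f(x)$.

For a compact interval $K$, let $K^j$ be the convex hull of its images under all words of length at most $10j$ in the original pair $a,b$. We fix compact intervals $K$ and $I$ with $K^{10}\subset\inte I$, and say that $K$ is \emph{deep} in $I$. We assume that the pair is \emph{normalised}: either $a$ has a fixed point in $I$, or $a,b>\id$ on $I$. All changes to the pair will take place in $I^1$.

\subsection{Lifting and change of basis:} Suppose that a homeomorphism carries the sign function of $f$ to that of $g$. A conjugacy from $f$ to $g$ inducing the same map on fixed points is obtained by choosing it on one step in each sign interval and extending equivariantly. Any two such conjugacies are joined by a path, again by linear interpolation.

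\begin{lem}\label{lift}
Suppose that $a$ has a fixed point in $I$. Let $(a_t,u_t)$ be a path starting at $(a,u)$ and constant outside $K^9$, along which the sign functions of $a_t$ and $u_t^{-1}a_t$ move by isotopies. Then there is a path $b_t$ starting at $b$ and constant outside $I$, with $[a_t,b_t]=u_t$.
\end{lem}
\begin{proof}
No sign interval of $a$ extends beyond both ends of $I$. On a sign interval that leaves $I$, keep $b$ on the outer part and extend inwards equivariantly. On the others choose $b_t$ continuously on a step. The family is then pointwise continuous, and hence continuous by monotonicity.
\end{proof}

Call a basis $(a',b')$ of the free group on $a,b$ \emph{adapted} if it has the following properties. Its commutator is $u$, and $a'$ has a fixed point in $I$. Its members and their inverses move points of $K^9$ no further than the original ones do. Finally, changing $a'$ in $K^9$ and $b'$ in $I$ changes $a$ and $b$ only in $I^1$.

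\begin{lem}\label{euclid}
If $u$ has no fixed point in $I$, there is an adapted basis. In general there is one after an arbitrarily small perturbation of $(a,b)$ in $K^1$.
\end{lem}
\begin{proof}
We may assume that $a,b>\id$ on $I$, and we run the Euclidean algorithm, starting from $(a_0,b_0)=(a,b)$. If $a_kb_k^{-1}$ has a fixed point in $I$, stop and take $(a_kb_k^{-1},b_k)$. If $a_kb_k^{-1}>\id$ on $I$, let it replace $a_k$. Otherwise $b_ka_k^{-1}>\id$ on $I$, and we let this replace $b_k$. These moves preserve the commutator, and the $a_k,b_k$ decrease on $I$. Moreover $a$ and $b$ are positive words in $a_k,b_k$, which move both ends of $I$ to the right. So if the trajectory of $x$ under the word for $a$ visits $I$, then $x\le\max I$ and $a(x)\ge\min I$, and likewise for $b$. Hence the final basis is adapted.

Suppose that the algorithm never stops. Each generator is then replaced infinitely often, as otherwise all iterates of the other one, starting in $K$, would stay in $K^1$. So the length of $a$ as a word in $a_k,b_k$ tends to infinity. If $u>\id$ on $I$, then $a_k>u$ on $K^2$, because $u=a_k\cdot b_ka_k^{-1}b_k^{-1}$. Whenever $b_k$ is replaced we have $b_k>a_k$ on $K^2$, so that $b_k>u$ there for all $k$. Then $a(y)\ge u^j(y)$ for $y\in K$ and all $j$, which is absurd. The case $u<\id$ is symmetric. This proves the first statement.

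In any case, for large $k$ one of the two generators, say $a_k$, moves some point near $K$ by as little as we like. It is a positive word in $a$ and $b^{-1}$ beginning with $a$. If we gradually lower $a$ and $b^{-1}$ by a small amount, it therefore ceases to exceed $\id$ on $I$. At the first moment that one of the words used up to stage $k$ does so, that word has a fixed point in $I$, and the algorithm stops.
\end{proof}

\subsection{Crossings:} In this subsection the basis is adapted, and we again call it $(a,b)$. Let $A$, $D$ and $W$ be the graphs of $a$, $\id$ and $u$. The points of $A\cap D$ and $A\cap W$ are called \emph{$D$-crossings} and \emph{$W$-crossings}. They correspond to the fixed points of $a$ and of $c$, and $b$ matches those of one type with their \emph{partners} of the other type.

Suppose that there are finitely many crossings over some interval in $K^9$. Then two conditions hold.
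\begin{itemize}
\item[(C1)] The crossings and the two ends of $A$ over this interval form a \emph{chain}, that is, a sequence increasing strictly in both coordinates.
\item[(C2)] Where the sign function of $a$ is greater than that of $c$ we have $u>\id$, and where it is smaller we have $u<\id$.
\end{itemize}

\begin{lem}\label{move}
Any continuous motion of $u$ over this interval, and of the crossings along $D$ and $W$, that preserves \textup{(C1)} and \textup{(C2)} is realised by a path of pairs. Here two crossings of different types may pass through one another at a fixed point of $u$.
\end{lem}
\begin{proof}
Let $(x_0,y_0)$ and $(x_1,y_1)$ be consecutive points of the chain. Between them the signs require that $l<a<m$, where $l$ is the maximum of some of the functions $\id,u$ and $m$ is the minimum of the others. We allow $l=-\infty$ and $m=+\infty$. With $\theta=(x-x_0)/(x_1-x_0)$, the function
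\[(1-\theta)\max(l,y_0)+\theta\min(m,y_1)\]
is strictly increasing, joins the two points, and lies strictly between $l$ and $m$ in the interior. It depends continuously on the data. The maps $a$ with both sign functions prescribed form a convex set, so we can first move to this model. Now apply Lemma \ref{lift}.
\end{proof}

Let $\mathcal S$ be the space of pairs with commutator $u$ that agree with the original pair outside $I^1$. Call two points of $\mathcal S$ \emph{equivalent} if no clopen subset separates them.

\begin{lem}[Births and deaths]\label{birth}
Let $E$ be a sign interval of $a$. Suppose that $p\in E$ and $q\in b(E)$ are not fixed by $u$, and that $(p,p)$ and $(q,u(q))$ can be added to the chain without violating \textup{(C1)} or \textup{(C2)}. Then the pair is equivalent to one with two new $D$-crossings near $p$, matched with two new $W$-crossings near $q$. Conversely, two such matched pairs can be cancelled, if each is consecutive in the chain and lies in one sign interval of $u$.
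\end{lem}
\begin{proof}
Say $a>\id$ on $E$. The formula above gives a map $a^*$ whose graph touches $D$ at $p$ and $W$ at $q$, and otherwise has the same signs as before. We may take $a^*$ to be linear with slope $1/2$ just before $p$ and slope $2$ just after $p$. Choose $b^*$ with $b^*(p)=q$, matching the other crossings as before, so that $(a^*,b^*)$ gives a point of $\mathcal S$. It suffices to approximate this point by pairs of both kinds, since Lemmas \ref{lift} and \ref{move} connect these to the pairs in the statement.

Choose a modification of $a^*$ near $p$ that either removes the fixed point or replaces it by two sign changes. Define $a_n$ near $p$ by rescaling this modification by $2^{-n}$, near $q$ by $a_n=ub^*a_n(b^*)^{-1}$, and elsewhere by $a^*$. The maps $c_n=u^{-1}a_n$ and $c_n'=b^*a_n(b^*)^{-1}$ agree near $q$, have the same sign function, and converge to $u^{-1}a^*$.

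Construct a conjugacy $l_n$ from $c_n'$ to $c_n$ that is trivial on the outer parts as in Lemma \ref{lift}, and close to the identity on a step of each other sign interval. Then $l_n\to\id$. This needs comment only for orbits passing the place where the fixed point $q$ was removed. By the choice of slopes, the map taking a step before $q$ to a step after $q$ along these orbits is independent of $n$, so convergence propagates past $q$. The pairs $(a_n,l_nb^*)$ are the required approximations.
\end{proof}

\subsection{Commutators without fixed points:} Call a set \emph{sparse} for $u$ if no step of $u$ contains two of its points.

\begin{lem}\label{capacity}
Suppose that $u$ has no fixed point in $I$. Then there is a finite set $Q$, sparse for $u$, with the following property. Let $u_t$ be a path starting at $u$, constant outside $K$ and without fixed points in $I$, for which $Q$ remains sparse. Then $u_t$ is the commutator of a path of pairs starting at $(a,b)$ and constant outside $I^1$.
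\end{lem}
\begin{proof}
Pass to an adapted basis, and say $u>\id$. Consider an interval between $K^2$ and $K^3$ over whose ends there is no crossing. The crossings of the two types form disjoint closed sets. Over this interval they therefore fall into finitely many packets of alternating type.

Lemma \ref{move} applies to packets just as to single crossings. Indeed, along a packet we can squeeze $A$ towards the curve that it crosses, and then copy it onto any other arc of that curve. So we can shrink each packet to a tiny arc. Let $Q=\{q_i\}$ consist of one point under each $W$-packet. Condition (C1) says that the $D$-packet between $q_i$ and $q_{i+1}$ lies over $(u(q_i),q_{i+1})$. Hence $Q$ is sparse. As long as it remains so, we can keep the $W$-packets over $Q$ and move the $D$-packets so as to preserve (C1).
\end{proof}

\subsection{Commutators with fixed points:} Call $u$ \emph{generic} on an interval if every neighbourhood of each of its fixed points there contains three successive points with signs $+,-,+$. The fixed set is then locally a Cantor set, and between any two sign intervals there are sign intervals of both signs. Genericity is a countable intersection of open conditions: for each pair of rational intervals $\overline{R'}\subset R$, either there is no fixed point in $\overline{R'}$ or the signs $+,-,+$ occur in $R$.

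For the rest of this section \emph{we assume that $u$ is generic on $I^1$ and has a fixed point in $K$.} An adapted basis is \emph{regular} if there are finitely many crossings over $K^5$, all of them are sign changes, and none is fixed by $u$.

\begin{lem}\label{regular}
The pair $(a,b)$ is a limit in $\mathcal S$ of pairs having a regular basis. If $a$ changes sign in $K$, this can be taken to be the original basis.
\end{lem}
\begin{proof}
We first observe that any generic $u'$ that is close to $u$, and equal to it outside $K^9$, is conjugate to $u$ by a homeomorphism supported in $I$ and close to the identity. To see this, cover the fixed points of $u$ in $K^9$ by finitely many short disjoint intervals whose ends are not fixed. If $u'$ is close enough, it has the same signs as $u$ off these intervals and has fixed points in each of them. In each, the two sign functions are homeomorphic by a back-and-forth argument. A conjugacy constructed as in Lemma \ref{lift} is then close to the identity. So we may perturb $(a,b)$ freely, provided that the new commutator $u'$ is generic.

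Apply Lemma \ref{euclid} and call the adapted basis $(a,b)$. If the fixed point of $a$ lies in $K^8$, make it a sign change, so that it persists. Choose $K^7\subset K'\subset K^8$ with ends not fixed by $a$. By a perturbation in $K'$ arrange the following: the fixed points of $a$ in $K^6$ are finitely many sign changes, $b$ sends none of them to a fixed point of $a$, and $a$ and $b$ have no common fixed point in $K'$. The basis is now regular. It remains so under small changes of $b$ in $K'$ and of $a$ in $K'\setminus K^6$, which we call free changes.

To compute $u'(y)$, put $x=a^{-1}b^{-1}(y)$. We need the values of $b$ at $x$ and $a(x)$, and those of $a$ at $x$ and $b(x)$. Suppose that $u'(y)=y$. If none of these three points lies in $K'$, then $u'=u$ near $y$. Otherwise one of the generators is used at two different points, near one of which it is free. For $x\in K^6$ this is because $a(x)\ne x$. For $x\in K'\setminus K^6$ it is because $x$ is not a common fixed point, and for $x\notin K'$ it is clear. So an arbitrarily small free change produces the signs $+,-,+$ near $y$. By Baire's Theorem, some small free change makes $u'$ generic.
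\end{proof}

Now let the basis be regular. A \emph{passage} is a maximal interval over which $A$ lies between $D$ and $W$. It is bounded by two consecutive crossings and lies in a sign interval of $u$. It contains no step of $b$, since $a$ and $c$ have opposite signs in it. A passage is \emph{full} if its ends are of different types, and \emph{partial} otherwise. We shall move passages in $K^3$, so that the partners of their ends lie in $K^4$.

\begin{lem}\label{slide}
The following moves can be made within an equivalence class.
\begin{enumerate}
\item Let $Z$ be a gap between passages, adjacent to a given passage. Let $G$ be a sign interval of $u$ whose end facing that passage lies in $\inte Z$. Then the passage can be moved into $G$, provided, if it is partial, that $u$ has the same sign on $G$ as on the passage.
\item If the passages under consideration lie in distinct sign intervals of $u$, then two consecutive crossings of different types can be exchanged, preserving this property.
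\end{enumerate}
\end{lem}
\begin{proof}
(1) Consider first a full passage, with $D$-crossing over $p$ and $W$-crossing over $q$. After moving it towards the end of its sign interval, we may assume that $q=u^{-2}(p)$ if $A$ descends through the passage, and $q=u(p)$ if $A$ ascends. These positions satisfy (C1) and (C2) whichever sign $u$ has at $p$. So by Lemma \ref{move} we can let $p$ run through $Z$.

Now consider a partial passage. By symmetry assume that $A$ dips across $D$ from above. Move its end in $\overline Z$ towards the end of the sign interval, until a point $(q,u(q))$ fits into the chain between its two crossings. Let $E$ be the positive sign interval of $a$ with $q\in b(E)$. If $E$ contains $Z$, choose $p$ in $G$ near the end facing the passage. Otherwise choose $p\in E$ very close to the end of $E$ nearest the passage. Apply Lemma \ref{birth} at $p$ and $q$. The passage becomes two full passages, and the crossings near $p$ do not separate them from $G$. Slide both into $G$ and cancel the four new crossings.

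(2) If the two crossings bound a full passage, slide it to a nearby sign interval of $u$ of the opposite sign. Otherwise we may assume by symmetry that a $D$-crossing $e$ is followed by a $W$-crossing $e'$, with $A$ below both curves in between. Then $u>\id$ at $e$ and $u<\id$ at $e'$. Move the crossing after $e'$ to the right to make room. Create $D$-crossings $f<f'$ just after $e'$, with partners just after the partner of $e$. Slide the full passage $[e',f]$ into the sign interval of $u$ containing $e$. The order is now $e,f,e',f'$. Cancel $e$ and $f$ with their partners. This leaves $e'$ followed by $f'$, which takes the place of $e$.
\end{proof}

We say that $g$ \emph{displaces} a closed interval $E$ if $g(E)\cap E=\emptyset$.

\begin{prop}\label{sort}
\textup{(1)} The pair $(a,b)$ is equivalent to one with a common fixed point in $K^3$.

\textup{(2)} Suppose that the original basis is regular and that $a$ has a fixed point in $K$. Then there are an interval $K^1\subset\widetilde K\subset K^2$ and an equivalent pair $(a',b')$ such that:
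\begin{itemize}
\item[(i)] $\widetilde K$ is covered by at most $30$ intervals, each displaced by $a'$ or by $u$;
\item[(ii)] $a'$ has a fixed point $z\in\widetilde K$ with $b'(z)\in\widetilde K$;
\item[(iii)] the graphs of $a',b'$ agree with those of $a,b$ in the quadrants $(\max\widetilde K,\infty)^2$ and $(-\infty,\min\widetilde K)^2$.
\end{itemize}
\end{prop}
\begin{proof}
By Lemma \ref{regular} there are pairs with a regular basis in any clopen set containing $(a,b)$. In (1) we only need, and only claim, the following: every clopen set containing $(a,b)$ contains a pair with a common fixed point in $K^3$. So we may assume that the basis is regular. Choose a fixed point $x_0$ of $u$, in or very near $K$, that is accumulated by fixed points from both sides. Using Lemma \ref{slide}(1), we can move the passages meeting a given interval about $x_0$, nearest first, into distinct sign intervals of $u$ close to $x_0$. By Lemma \ref{slide}(2) we can then shuffle their crossings of the two types in any way.

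(1) If $a$ has no fixed point in $K^1$, create some near $x_0$ by Lemma \ref{birth}. Now gather the passages meeting $K^2$, and make some $D$-crossing adjacent to its partner. As $A$ crosses in the same direction at both, they bound a full passage. Slide it onto a fixed point of $u$. This point is then fixed by both generators.

(2) Choose $\widetilde K$ with ends outside all passages, and gather the passages in it. Shuffle so that all $D$-crossings precede all $W$-crossings. There is then at most one full passage, and we may assume that it spans at most two steps of $u$. Move all the partial passages of each type into one sign interval of $u$, and contract them into a tiny interval. A neighbourhood of all these passages is now covered by at most $10$ intervals displaced by $u$.

Over each of the at most four remaining intervals of $\widetilde K$, the graph $A$ lies above both curves or below both. By convexity we can push it arbitrarily close to the upper left, respectively lower right, corner of the rectangle spanned by its ends. The new map displaces the whole interval except for small neighbourhoods of its ends. These neighbourhoods are either already covered, or lie at an end of $\widetilde K$ and are themselves displaced. This gives (i). Property (ii) holds at the start and is preserved.

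Finally, the number of crossings of each type in $\widetilde K$ has not changed. We can return any crossings outside $\widetilde K$ to their places, and restore $a$ there by convexity. In the two quadrants $b$ still conjugates $a'$ to $u^{-1}a'$. So we can deform $b'$ through conjugacies until (iii) holds.
\end{proof}

\section{Deformations near measured minimal sets}\label{handles}

\subsection{Handles:} A \emph{handle} is an embedded once-holed torus $H$ in a leaf. We push it off the plates and flow along $V$ to obtain a box $H\times J$. A nearby foliation has holonomies $a,b$ along standard generators, which we extend arbitrarily to $\R$. The holonomy $u=[a,b]$ along the oriented boundary is called the \emph{load}. Moving the base point a quarter of the way around $\partial H$ replaces $(a,b)$ by $(b,a^{-1})$ and conjugates the load. Thus we can always assume that the pair is normalised.

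A horizontal foliation of the box is determined by $(a,b)$ up to fiber-preserving isotopy, and its restriction to $\partial H\times J$ is determined by $u$. So if $I^2\subset\inte J$, any pair in $\mathcal S$ defines a foliation carried by the frame and unchanged outside $H\times I^2$. This gives a continuous map $\mathcal S\to X$. In the same way, if two disjoint handles are joined by an arc, we may change both pairs as long as the product of the loads is kept.

\begin{lem}\label{generic}
By an arbitrarily small perturbation in $X$ the load can be made generic on any compact subinterval of $J$. If $u$ or $a$ has a given fixed point, we can arrange that it changes sign near this point.
\end{lem}
\begin{proof}
A fixed point of $u$ gives a simple closed curve $\delta$ in a leaf $L$. It is freely homotopic to $\partial H$, which is essential in its leaf and hence in $M$. So either $\delta$ is non-separating in $L$, or each side of it is non-compact or has positive genus. Every homeomorphism of $[0,1]$ is a commutator. Hence in all cases $\pi_1(L)$ has an action on $[0,1]$ in which $\delta$ acts in any prescribed way. Blowing up $L$ produces the signs $+,-,+$ near the fixed point. The same argument applies to $a$, and Baire's Theorem gives the rest.
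\end{proof}

\subsection{Creating a fixed point:} Let $C_n\subset X$ be clopen sets, and suppose that $\varphi_n\in C_n$ converges to $\varphi$. To \emph{adjust} this sequence is to pass to a subsequence and replace each $\varphi_n$ by another element of $C_n$, so that the limit is still $\varphi$.

\begin{prop}\label{fixed}
Let $\MM$ be a measured minimal set of $\varphi$. After adjusting the sequence, there is a handle in a leaf of $\MM$ whose loads for $\varphi_n$ have fixed points converging to its base point.
\end{prop}

We assume that this is false, and first show that all loads must then move at comparable speeds. A \emph{configuration} consists of handles $H_0,\dots,H_m$ in a leaf of $\MM$, where each $H_i$ with $i\ge1$ is disjoint from $H_0$ and joined to its base point by an embedded arc whose interior misses both. Let $w_0,\dots,w_m$ be the loads for $\varphi_n$, transported to the transversal through this base point.

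\begin{lem}\label{compare}
If Proposition \ref{fixed} fails, then for each configuration there is a neighbourhood $J$ of the base point such that the following holds for all large $n$. The $w_i$ have no fixed points in $J$, and all have the same sign there. If this sign is positive, then every positive word $w$ of length $r$ in $w_1,\dots,w_m$ satisfies
\[w(x)\ge w_0^{\,r-1}(x)\qquad\text{whenever }x,w(x)\in J.\]
\end{lem}
\begin{proof}
Otherwise the conclusion fails along a subsequence for intervals $J_n$ shrinking to the base point. The holonomy of $\varphi$ fixes this point. So we can choose shrinking intervals $K_n$ and $I_n$ with $J_n$ deep in $K_n$ and $K_n$ deep in $I_n$, for all the handles. For large $n$ no load has a fixed point in $I_n$, as otherwise the proposition would hold. Let $Q$ be the set given by Lemma \ref{capacity} for $H_0$.

Say $w_i>\id$, and consider a step $[x,w_i(x)]$ with $x$ near $J_n$. Let $g_t\ge\id$ be an isotopy supported close to this step, with $g_1(x)=w_i(x)$. Replace $w_i$ by $g_t^{-1}w_i$ and $w_0$ by $w_0g_t$, up to the first time $t_1$ at which one of them has a fixed point. The product is unchanged. The first load moves towards the identity, so Lemma \ref{capacity} applies to it. The lemma also applies to the second if $w_0<\id$, or if $w_0>\id$ and the step misses $Q$.

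In these two cases we obtain a path in $C_n$, defined for $t<t_1$ and supported in a box of small height. By Lemma \ref{compact} it has a limit point in $C_n$ as $t\to t_1$, after small gauge transformations. One of the loads of this limit collapses to a map with a fixed point, and so has a fixed point itself. As the proposition fails, this cannot happen for infinitely many $n$.

Thus all the signs agree, the case $w_i<\id$ being symmetric. If they are positive, then each such step meets $Q$. Since $Q$ is finite, so does each half-open step $(x,w_i(x)]$. Hence $(x,w(x)]$ contains $r$ points of $Q$. As $Q$ is sparse for $w_0$, the inequality holds on $J_n$, which is a contradiction.
\end{proof}

The conclusion depends only on the based homotopy classes of the loops involved. By Lemma \ref{sack}, compact pieces of leaves of $\MM$ lift homeomorphically to all nearby leaves of $\MM$. By compactness it follows that the size of $J$ and the threshold for $n$ can be chosen uniformly for all configurations of bounded size.

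\begin{proof}[Proof of Proposition \ref{fixed}]
We continue to assume that the proposition fails. If $\MM$ is a compact leaf, then the loads of a standard system of handles all have the same sign, while their product is the identity. This is absurd. So let $L\subset\MM$ be a non-compact leaf.

\medskip
\textbf{Step 1: The geometry of $L$.} Use the invariant measure to assign a height to each point of $T$. Each wall map changes heights by a constant, and at most two points of $\MM$ in a fiber have the same height. So balls in $L$ satisfy a uniform polynomial growth bound, as observed by Plante \cite{Pl}.

It follows that $L$ is not planar. Indeed, $L$ is hyperbolic with injectivity radius bounded below. If it were planar, filling in the discs bounded by a connected compact region would give a disc, or a planar region whose boundary curves are all essential. The number of these curves is then bounded by a multiple of their length. By Gauss--Bonnet $L$ would satisfy a linear isoperimetric inequality, and so grow exponentially.

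Thus $L$ contains a handle. By minimality its lifts give a family of disjoint, uniformly separated handles in $L$ that comes within bounded distance of every point. Collapse each to a marked point, and triangulate the resulting surface with bounded geometry and with the marked points among the vertices. Contract a spanning forest of bounded trees, each containing one marked point. Now restore the handles. We obtain a graph in $L$, of bounded valence and with edges of bounded length, whose complementary regions we call triangles. Each vertex $v$ has its own handle $H_v$, lying in an adjacent triangle and joined to $v$ by a short arc. There is $\kappa>0$ such that any finite set $\Omega$ of triangles contains at least $\kappa|\Omega|-|\partial\Omega|$ of these handles.

\medskip
\textbf{Step 2: Tiles.} Fix $\epsilon>0$. Repeatedly remove from the dual graph of $\Omega$ a ball whose boundary, in what remains, has at most $\epsilon$ times its size. By polynomial growth the radii can be bounded independently of $\Omega$. This divides $\Omega$ into connected pieces of bounded size by cutting along at most $\epsilon|\Omega|$ edges. In each piece, join the boundary components by disjoint embedded arcs between vertices, avoiding the $H_v$ and their arcs, and cut along these too. We obtain \emph{tiles} of bounded size, each with one boundary component. Counting each edge or arc as one side, their total number of sides is
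\[\ell\le3\,(2\epsilon|\Omega|+|\partial\Omega|).\]
Only configurations of bounded size will occur below. We fix $n$ so large that Lemma \ref{compare} applies to all of them, and that the $\varphi_n$-holonomy around any tile keeps the base points well inside the intervals $J$. This choice does not depend on $\Omega$. All loads have the same sign, which by symmetry we take to be positive.

\medskip
\textbf{Step 3: Counting steps.} Let $w_v$ be the load of $H_v$. For $y$ near $v$ on its transversal, let $N_v(y)$ be the integer $k$ with $w_v^k(v)\le y<w_v^{k+1}(v)$. For a side $e$ from $v$ to $v'$ with $\varphi_n$-holonomy $g_e$, put $\tau(e)=N_{v'}(g_e(v))$. We claim that
\begin{equation}\label{cocycle}
|N_{v'}(g_e(y))-N_v(y)-\tau(e)|\le c_0
\end{equation}
for an \emph{absolute} constant $c_0$. If $v\ne v'$, apply Lemma \ref{compare} to $H_v$ and $H_{v'}$ joined along $e$, in both orders. It shows that the numbers of steps of the two loads in any interval differ by a bounded amount. If $v=v'$, pull the loop $e$ across another nearby vertex, so that it becomes two embedded arcs. This proves the claim. In particular $|\tau(e)+\tau(\bar e)|\le c_0$ for the reversed side $\bar e$.

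Consider a tile of genus $g$, based at a vertex $v$ on its boundary. Its boundary holonomy is a product of the loads of $g$ handles, all but at most one of which can be taken disjoint from $H_v$. All the factors are positive. So by Lemma \ref{compare} this holonomy moves $v$ by at least $g-2$ steps of $w_v$. With \eqref{cocycle} this gives
\[g-2\le\sum_e\big(\tau(e)+c_0\big),\]
where $e$ runs over the sides of the tile. Now sum over all tiles. The sides not in $\partial\Omega$ occur in opposite pairs, so for an absolute constant $c_1$ we get
\[\kappa|\Omega|-|\partial\Omega|\le c_1\ell+\tau_{\max}|\partial\Omega|.\]
Here $\tau_{\max}$ bounds $|\tau|$ on the edges of the graph. It is finite by compactness, since $n$ is fixed. By polynomial growth $|\partial\Omega|/|\Omega|$ can be made arbitrarily small. Hence $\kappa\le6c_1\epsilon$, which is false for small $\epsilon$.
\end{proof}

\section{Topology of the space of taut foliations}\label{final}

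\subsection{Removing invariant measures:} Let $C_n\subset X$ be non-empty clopen sets. We call $\varphi\in X$ a \emph{limit} if it is the limit of points $\varphi_n\in C_n$ along a subsequence. Clopen sets are gauge invariant, so limits exist by Lemma \ref{compact}.

\begin{prop}\label{limit}
There is a limit without measured minimal sets.
\end{prop}
\begin{proof}
The \emph{type} of a compact leaf containing no plate is its number of plaques in each prism. By normal surface theory, a foliation has finitely many types of such leaves, and two leaves of the same type bound a product region in $N$. Choose a limit $\varphi$ that lexicographically minimises the following three numbers: the number of plates lying in compact leaves, the number of types, and the number of measured minimal sets that are not compact leaves.

Suppose that these are not all zero. We choose a minimal set $\MM$ and a transverse interval $[p,p']$ according to the first non-zero number.
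\begin{enumerate}
\item Let $\MM$ be a compact leaf containing a plate, and let $p=p'$ lie on it.
\item No compact leaf contains a plate, so the leaves of any one type form a closed set. Choose a type, let $p$ and $p'$ lie on its lowest and highest leaves, and let $\MM$ be the lowest.
\item Let $\MM$ be any measured minimal set, and let $[p,p']$ be a short interval with ends in $\MM$ whose interior meets $\MM$.
\end{enumerate}
In each case we take the interval on the transversal at the base point of the handle $H$ given by Proposition \ref{fixed}, with this point as one of its ends. The holonomy of $\varphi$ over $H$ fixes $p$ and $p'$, and there is a box $H\times J$ with $[p,p']\subset\inte J$.

Apply Lemma \ref{generic} and Proposition \ref{sort}(1) on intervals shrinking to the base point. This adjusts the sequence so that $a_n$ and $b_n$ have a common fixed point near it. By Lemmas \ref{generic} and \ref{regular} we can adjust again so that Proposition \ref{sort}(2) applies, in the original basis, to an interval $K_n\supset[p,p']$. In cases (1) and (2) we take $K_n$ and $I_n$ to be fixed small neighbourhoods of $[p,p']$. In case (3) we let them shrink to $[p,p']$. Let $\varphi_n'\in C_n$ be the resulting connections.

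Apply Lemma \ref{compact} to the $\varphi_n'$, marking the ends of the displaced intervals and of their images. We obtain a new limit $\hat\varphi$ and a collapse $\pi$. This collapse intertwines the holonomies of $\hat\varphi$ and $\varphi$ along paths that avoid the modified part of the box. Let $\hat K$ be the limit of the intervals $\widetilde K_n$. By (ii), both $\hat a$ and $\hat c$ have fixed points in $\hat K$. By (i), every point of $\hat K$ is moved by $\hat a$ or $\hat u$, and hence by $\hat a$ or $\hat c$. Its orbit then converges to a fixed point. By Lemma \ref{sack}, \emph{no measured minimal set of $\hat\varphi$ meets $\hat K$.}

In cases (1) and (2), consider a compact leaf of $\hat\varphi$. If it avoids the modified region, then $\pi$ takes it to a compact leaf of $\varphi$ that misses $[p,p']$. Otherwise it meets the transversal near $\hat K$, say above it. Let $y$ be the lowest such point. Extend $a,b$ to standard generators of $\pi_1(\MM)$, the others avoiding $H$. None of these generators or their inverses carries $y$ below $\hat K$. For $a$ and $b$ this follows from (ii), and the others preserve $\pi^{-1}([p,p'])\subset\hat K$. By the choice of $y$, they all fix $y$. By (iii), $\pi(y)$ is then fixed by the corresponding holonomy of $\varphi$. So again our leaf corresponds to a compact leaf of $\varphi$ that misses $[p,p']$. This correspondence preserves the plates contained in a leaf, and in case (2) it preserves types. Hence in case (1) the first number drops. In case (2) the first number stays zero and the second drops.

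In case (3) the modified region lies over $\pi^{-1}([p,p'])$, and $\hat K$ contains $\pi^{-1}((p,p'))$. The leaves of $\varphi$ through $p$ and $p'$ are dense in $\MM$, and they stay connected when the copies of $H$ at these two heights are removed. So they contain paths from these points to $(p,p')$ that stay outside the box. Consequently every leaf of $\hat\varphi$ that meets the modified region meets $\hat K$. Each measured minimal set of $\hat\varphi$ therefore avoids this region, and $\pi$ takes it to a measured minimal set of $\varphi$ other than $\MM$. In particular, it is not a compact leaf. Two of them cannot have the same image, as $\pi$ has only countably many non-trivial fibers. So the third number drops.

In each case we have contradicted the choice of $\varphi$.
\end{proof}

\begin{thm}\label{components}
If the plates of a frame are discs and it carries only taut foliations, then $X$ has finitely many connected components.
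\end{thm}
\begin{proof}
Otherwise we could split $X$ repeatedly to get infinitely many disjoint non-empty clopen sets $C_n$. By Proposition \ref{limit} they have a limit without measured minimal sets. Each of its neighbourhoods meets infinitely many $C_n$, contradicting Proposition \ref{drain}.
\end{proof}

\subsection{Local path connectedness:}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\F$ be taut and choose a frame with disc plates that carries it. Let $X_0\subset X$ be the open set of taut connections, let $U\subset X_0$ be open, and let $\varphi\in U$.

Across each wall choose finitely many arcs in leaves of $\varphi$, at closely spaced heights, disjoint from each other and from the plates. Add thin discs around these arcs as new plates. If the heights are close enough, every foliation carried by the new frame has its old connection in $U$. So Theorem \ref{components} applies to the space $X'$ of the new frame, and Lemma \ref{section} gives a continuous map $X'\to U$. Every connection near $\varphi$ is joined in $U$ to the image of this map, by a small isotopy making it tangent to the new plates. Thus some neighbourhood of $\varphi$ meets only finitely many components of $U$. These are closed in $U$, so the component of $\varphi$ is a neighbourhood of $\varphi$.

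Hence $X_0$ is locally connected. A locally connected, completely metrizable space is locally path connected, by the Mazurkiewicz--Moore--Menger Theorem \cite[\S50]{Kur}. Finally, any foliation near $\F$ is joined by a short path to one carried by the frame, and then by a short linear path to the image of the section through $\F$. The theorem follows.
\end{proof}

\subsection{Finiteness:} The remaining ingredient is the following.

\begin{thm}[Gabai {\cite[Section 6]{Gab}}]\label{gabai}
A closed, orientable, atoroidal $3$-manifold contains finitely many essential branched surfaces such that every nowhere dense essential lamination is, up to isotopy, fully carried by one of them.
\end{thm}

\begin{proof}[Proof of Theorem \ref{A}]
Given a taut foliation, blow up a countable dense set of leaves and insert product foliations. This is a deformation through taut foliations. The result contains a nowhere dense essential lamination $\lambda$ whose complementary regions are foliated as products. After an isotopy, $\lambda$ is fully carried by one of the branched surfaces $B$ of Theorem \ref{gabai}, and contains the horizontal boundary of its fibered neighbourhood $N(B)$.

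We pass from $B$ to a frame in the usual way (cf.\ the treatment of Reebless foliations in \cite{AL}). Since $B$ has no monogons or discs of contact, the vertical boundary annuli of $N(B)$ are isotopic to vertical annuli in the complementary regions of $\lambda$. So the complement of $N(B)$ is a product, and the fibers of $N(B)$ extend across it to the orbits of a vector field $V$. Taking one level surface in each component as a plate gives a frame, which depends only on $B$ and its coorientation. After an isotopy in the complementary regions of $\lambda$, our foliation is topologically transverse to $V$ and contains the plates in its leaves. It is then isotopic to the foliation that Lemma \ref{section} assigns to its connection.

Conversely, any foliation carried by this frame splits to a lamination fully carried by $B$. Such a lamination is essential by \cite[Theorem 1]{GO}. So the foliation has no torus leaves, and is taut.

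Now suppose that there were infinitely many classes. Infinitely many of them would be represented by flat connections $\varphi_n$ of a single such frame. By Lemma \ref{compact} we may assume that the $\varphi_n$ converge. By Lemma \ref{section} the corresponding foliations converge to a taut foliation. By Theorem \ref{B} all but finitely many of them lie in its path component, which is a contradiction.
\end{proof}

Two questions remain open. The first is whether Theorem \ref{A} holds up to homeomorphism on toroidal manifolds. Our argument fails near a torus leaf, where the load of a handle is always trivial. The second is whether smooth taut foliations on a hyperbolic manifold fall into finitely many classes under smooth deformations. The conjugacies and blow-ups used here are only continuous, and on toroidal manifolds the two kinds of deformation are known to differ \cite{Bow}.

\end{document}
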